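\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\gs}{\gamma_{\mathrm{str}}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\nest}{\operatorname{nest}}

\begin{document}
\title{\bf The KPZ universality classes of random hyperbolic surfaces\\ coupled to geodesic loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weil--Petersson surfaces with many cusps are known to behave as pure two-dimensional gravity. We couple them to matter by summing over collections of disjoint simple closed geodesics, with weight $ne^{-s\ell}$ per geodesic of length $\ell$, and solve this $O(n)$ model for $0<n<2$. It has exactly one phase transition. In every genus and every phase the partition function obeys the Knizhnik--Polyakov--Zamolodchikov formula, and all central charges in $(-2,1)$ occur. The proof covers a large class of weights, among them the Poincar\'e series of simple multicurves, which turns out to have an Ising critical point. In the dense and dilute phases the outermost loop lengths converge to those of a conformal loop ensemble on a Liouville quantum disk. Finally, averaging over twists gives access to the uniformization: the mean conformal modulus per nested loop converges to the Schramm--Sheffield--Wilson constant.
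\end{abstract}

\tableofcontents

\section{Introduction}

Two-dimensional quantum gravity comes in a family of universality classes, labelled by the central charge $\mathbf c$ of the matter on the surface. The KPZ formula \cite{KPZ} predicts the critical exponents of each class. Random planar maps decorated by loops realize these predictions for $-2<\mathbf c<1$.

Hyperbolic surfaces sampled from the Weil--Petersson measure offer a second route to quantum gravity, in which every sample is a Riemann surface from the outset. With many cusps they belong to the class $\mathbf c=0$. Their volumes have the exponent of pure gravity \cite{MZ}, and in genus $0$ they converge to the Brownian sphere \cite{BC}. Budd, Meeusen and Zonneveld \cite{BMZ} extended the underlying tree bijection to geodesic boundaries, and pointed out that heavy-tailed boundary weights should lead to other classes. Such weights have to be tuned by hand. Castro \cite{Castro} proposed that they arise from a gas of geodesic loops. She checked that the tails are consistent with this, and conjectured that the phase diagram is the one known for maps.

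The goal of this paper is to solve that model, and to identify its universality classes through their exponents, their loop lengths and their conformal structure.

\subsection{Main results}

Fix a measurable function $w:(0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{eq:w}
w(t)\le\frac{\nu}{e^t-1}\quad\text{for all }t,\qquad w(t)=ne^{-t}+O(e^{-(1+\eta)t})\quad\text{as }t\to\infty,
\end{equation}
with $0<n\le\nu<2$ and $\eta>0$. Write $n=2\cos\pi b$ with $b\in(0,\frac12)$. Given a \emph{tension} $s>0$, a geodesic of length $\ell$ receives the weight $f(\ell)=w(s\ell)$. Castro's model is $w(t)=ne^{-t}$. A \emph{loop configuration} on a hyperbolic surface $\X$ is a possibly empty set $\Gamma$ of disjoint simple closed geodesics in its interior. On the moduli space of genus-$g$ surfaces with $N$ labelled cusps we consider
\[
Z_{g,N}(s)=\int_{\mathcal M_{g,N}}\sum_\Gamma\prod_{\gamma\in\Gamma}f(\ell_\gamma(\X))\dd\mathrm{Vol}_{\mathrm{WP}}(\X).
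\]

\paragraph{Phase diagram.} Our first result gives the growth of these weighted volumes.

\begin{theorem}\label{thm:kpz}
There is a critical tension $s_c\in[0.64,0.77]$ such that for all $s>0$ and $g\ge0$, as $N\to\infty$,
\[
\frac{Z_{g,N}(s)}{N!}\sim C_g(s)\,x_c(s)^{-N}N^{(2-\gs)(g-1)-1},\qquad
\gs=\begin{cases}-1/2&s>s_c\quad\text{(generic)},\\ -b&s=s_c\quad\text{(dilute)},\\ -b/(1-b)&s<s_c\quad\text{(dense)},\end{cases}
\]
with $C_g(s),x_c(s)>0$. On $(0,s_c]$ the function $x_c$ agrees with an entire function $x_*$, and $x_c(s)-x_*(s)\sim C(s-s_c)^{1/b}$ as $s\downarrow s_c$, with $C>0$.
\end{theorem}

For $s\le s_c$ we use the following parameters, with the upper sign in the dilute phase and the lower sign in the dense phase:
\begin{equation}\label{eq:par}
\beta=2\pm b,\qquad\alpha=\beta-\tfrac12,\qquad p=\beta-b,\qquad\kappa=\frac4{1\pm b},\qquad\mathbf c=1-\frac{6b^2}{1\pm b}.
\end{equation}
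Then $\gs=\frac1{12}\big(\mathbf c-1-\sqrt{(1-\mathbf c)(25-\mathbf c)}\big)$, which is the KPZ formula. One special case concerns the integral simple multicurves, whose components carry positive integer multiplicities.

\begin{corollary}\label{cor:ising}
The integral over $\mathcal M_{g,N}$ of the Poincar\'e series $\sum_\gamma e^{-s\ell_\gamma(\X)}$ of integral simple multicurves is asymptotic to $C_g(s)N!\,x_c(s)^{-N}N^{\frac52(g-1)-1}$ for every $s>0$ but one. At the exceptional value, $\frac52$ is replaced by the Ising exponent $\frac73$, and the third derivative of $x_c$ changes abruptly: $x_c-x_*\sim C(s-s_c)^3$ as $s\downarrow s_c$.
\end{corollary}
\begin{proof}
Summing over multiplicities gives $w(t)=1/(e^t-1)$. Hence $n=1$ and $b=\frac13$.
\end{proof}

\paragraph{Loop lengths.} Let $s\le s_c$. The \emph{critical disk} of perimeter $L$ is the random loop-decorated sphere with one geodesic boundary of length $L$ and a random number $N$ of cusps, with law proportional to $\frac{x_c^N}{N!}\prod_{\gamma\in\Gamma}f(\ell_\gamma)\dd\mathrm{Vol}_{\mathrm{WP}}$. We will see that this measure is finite. Consider also the centred stable process with L\'evy measure $y^{-1-\alpha}\mathbf 1_{y>0}\dd y$, and let $\tau$ be its hitting time of $-1$.

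\begin{theorem}\label{thm:lengths}
As $L\to\infty$, the ranked lengths of the outermost loops of the critical disk, divided by $L$, converge in finite-dimensional distributions to the ranked jumps of the stable process before $\tau$, under the law biased by $1/\tau$.
\end{theorem}

This limit is the law of the quantum lengths of the outermost loops of a conformal loop ensemble $\mathrm{CLE}_\kappa$ on an independent Liouville quantum disk of unit perimeter, with $\gamma^2=\min(\kappa,16/\kappa)$. For $\kappa>4$ one uses the generalized disk. See \cite{MSW} and \cite[Section~4]{ACSW}. Given the lengths, the interiors of our loops are independent critical disks, so the theorem extends to every generation of loops.

\paragraph{Uniformization.} The \emph{pointed} critical disk is obtained by biasing by $N$ and marking a uniform cusp. Let $\nest(\X)$ count the loops that separate this cusp from the boundary. Attach a half-infinite flat cylinder to the boundary and fill in all punctures. Uniformize the resulting sphere so that the marked cusp is at $0$, the end of the cylinder is at $\infty$, and $\X$ has logarithmic capacity $1$. The region inside the unit-length horocycle of the marked cusp then has a conformal radius at $0$, which we denote by $e^{-\md(\X)}$.

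\begin{theorem}\label{thm:conf}
Suppose that $w$ is bounded and $s\le s_c$. For the pointed critical disk, as $L\to\infty$,
\[
\E[\nest(\X)]\sim\frac{\cot\pi b}{\pi}\log L,\qquad\E[\md(\X)]\sim\frac{1\pm b}{b}\log L.
\]
In particular,
\begin{equation}\label{eq:ssw}
\frac{\E[\md(\X)]}{\E[\nest(\X)]}\longrightarrow\frac{\pi\tan\big(\pi(1-4/\kappa)\big)}{\kappa/4-1}.
\end{equation}
\end{theorem}

The right-hand side of \eqref{eq:ssw} is the mean decrease of the logarithmic conformal radius from one nested $\mathrm{CLE}_\kappa$ loop to the next \cite{SSW}. For $n=1$ it equals $2\sqrt3\,\pi$ (percolation) or $4\sqrt3\,\pi$ (Ising). The Liouville parameter is visible as well. By \eqref{eq:WP} below the critical disk has of order $L^p$ cusps on average, and the theorem reads $(2-\gamma^2/2)\,\E[\md(\X)]\sim\log L^p$. This matches the mass $r^{2-\gamma^2/2+o(1)}$ of a ball of radius $r$ around a typical point of the Liouville measure. No result about Liouville quantum gravity or CLE enters the proof.

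\paragraph{Distances.} Finally, the three-point function of \cite{BMZ} can be evaluated in the new classes. Sample a loop-decorated sphere with $3+N$ cusps, conditioned on the first three cusps lying in one component of $\X\setminus\Gamma$. Let $D=d(h_1,h_2)-d(h_1,h_3)$, where the $h_i$ are their unit-length horocycles and $d$ is the distance within that component.

\begin{corollary}\label{cor:dist}
For some $C(s)>0$, we have $\operatorname{Var}D\sim C(s)N^{1/2}$ if $s\ge s_c$, and $\operatorname{Var}D\sim C(s)N^{1/(2-2b)}$ if $s<s_c$.
\end{corollary}

\subsection{Discussion}

\paragraph{Relation with planar maps.} The $O(n)$ model on maps was solved by matrix integrals in \cite{Kostov,EK}. Its gasket decomposition is due to Borot, Bouttier and Guitter \cite{BBG}, and the phase diagram of their rigid model was justified in \cite{BuddChen}. Higher genus is treated in \cite{BGF} and nesting in \cite{BBD}. Theorem~\ref{thm:lengths} is the analogue of a result of Chen, Curien and Maillard \cite{CCM}. The phase diagrams in these works come from explicit solutions of a functional equation. We know of no explicit solution here, and we use the classical method only locally, in Lemma~\ref{lem:edge}. The global information comes from positivity and from a maximum principle.

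\paragraph{Relation with Weil--Petersson volumes.} At fixed $g$ and $N$, the integrals $Z_{g,N}$ are the twisted volumes of Andersen, Borot and Orantin \cite{ABO}, who also proved the twisted Mirzakhani recursion that underlies Section~\ref{sec:peel}. The weight in Corollary~\ref{cor:ising} appears in \cite{MV,FM}. A reading of Mirzakhani's recursion as a pants decomposition adapted to the surface is announced in \cite{BC}. Our averaging over twists combines complex earthquakes \cite{McMullen} with the mean value property, in the spirit of Herman \cite{Herman}. The conformal radius of a pair of pants was computed by F{\i}rat \cite{Firat}.

\paragraph{Scaling limits.} Theorem~\ref{thm:conf} concerns expectations. We do not prove convergence of the area measure, of the loops as curves, or of the metric. Such convergence results have recently been obtained for tree-weighted maps \cite{HY} and announced for Fortuin--Kasteleyn maps \cite{OAI}. They remain open for the present model.

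\section{A linear string equation}

We first reduce the model to a linear integral equation with a free endpoint, and then study its solutions near the largest possible endpoint. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{The gasket decomposition}

For a weight $\mu$ on boundary lengths let $F_g[\mu]=\sum_k\frac1{k!}\int V_{g,k}\dd\mu^{\otimes k}$ be the generating function of Weil--Petersson volumes, normalized by $V_{1,1}(L)=(L^2+4\pi^2)/48$. The functional derivative $\partial_\ell^\mu=\delta/\delta\mu(\ell)$ adds a boundary of length $\ell$. Put
\[
e_\ell(r)=I_0(\ell\sqrt{2r}),\qquad\Phi(r)=\frac{\sqrt r}{\sqrt2\,\pi}J_1(2\pi\sqrt{2r}),\qquad Y(r)=\int e_\ell(r)\dd\mu(\ell)-\Phi(r).
\]
Let $R$ be the formal solution of the string equation $Y(R)=0$ \cite[Corollary~4]{BMZ}, and set $M=-Y'(R)$ and $T_k=Y^{(k)}(R)$. We use the known formulas \cite{IZ,Budd,BZ}
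\begin{equation}\label{eq:IZ}
F_0=\frac12\int_0^RY^2\dd r,\qquad F_1=-\frac{\log M}{24},\qquad F_g=M^{2-2g}\sum\langle\tau_2^{d_2}\tau_3^{d_3}\cdots\rangle_g\prod_{k\ge2}\frac{(T_k/M)^{d_k}}{d_k!}\quad(g\ge2).
\end{equation}
The sum is over $\sum(k-1)d_k=3g-3$, and the intersection numbers in it are positive. Differentiating $F_0$ gives
\begin{equation}\label{eq:dF}
\partial^\mu_\ell F_0=\int_0^RYe_\ell\dd r,\qquad\partial^\mu_\ell\partial^\mu_{\ell'}F_0=\int_0^Re_\ell e_{\ell'}\dd r,\qquad\partial^\mu_\ell\partial^\mu_{\ell'}\partial^\mu_{\ell''}F_0=\frac{(e_\ell e_{\ell'}e_{\ell''})(R)}{M}.
\end{equation}

By Mirzakhani's integration formula \cite{Mirz}, in the form of \cite{ABO,MV}, $Z_{g,N}$ is a sum over stable graphs of genus $g$ with $N$ legs, weighted by $1/|\mathrm{Aut}|$. Vertices carry Weil--Petersson volumes and edges carry the measure $\ell f(\ell)\dd\ell$. Let $\mathcal F_g(x)=\sum_NZ_{g,N}x^N/N!$, and let $W(L)$ be the analogous series for spheres with an extra boundary of length $L$.

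The \emph{gasket} of such a disk is the component of $\X\setminus\Gamma$ that touches the boundary. Each of its other ends is a cusp, or a loop with another disk behind it. Therefore
\begin{equation}\label{eq:mu}
W(L)=\int_0^RYe_L\dd r\qquad\text{for the weight}\qquad\mu=x\delta_0+\ell f(\ell)W(\ell)\dd\ell.
\end{equation}
This is Castro's fixed-point equation. In terms of $Y$ it becomes linear:
\begin{equation}\label{eq:lin}
Y=x-\Phi+K_RY,\qquad Y(R)=0,
\end{equation}
where
\[
K_Ru(r)=\int_0^RK(r,r')u(r')\dd r',\qquad K(r,r')=\int_0^\infty\ell f(\ell)e_\ell(r)e_\ell(r')\dd\ell.
\]

\subsection{The resolvent}

Set $a=s/2$ and $R_*=a^2/2$, and write $K$ also for the operator $K_{R_*}$. We will need the Abel transform $\mathcal A$ and two standard integrals:
\begin{equation}\label{eq:abel}
\mathcal Au(z)=\int_0^{z^2/2}\frac{u(r)\dd r}{\sqrt{z^2-2r}},\qquad\mathcal Ae_\ell(z)=\frac{\sinh\ell z}{\ell},\qquad\int_0^\infty e^{-z\ell}e_\ell(r)\dd\ell=\frac1{\sqrt{z^2-2r}}.
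\end{equation}
The transform of an entire function is entire. The resolvent kernel
\[
G_R(r,r')=\sum_{k\ge0}\int_{[0,R]^k}K(r,r_1)K(r_1,r_2)\cdots K(r_k,r')\dd r_1\cdots\dd r_k
\]
is a power series in $R,r,r'$ with nonnegative coefficients.

\begin{lemma}\label{lem:res}
\emph{(i)} $K$ maps the function $(R_*-r)^{-1/2}$ to at most $\nu/2$ times itself.

\emph{(ii)} For complex $|R|,|r|\le R_*-\epsilon$ and $|r'|\le R_*$ we have $|G_R(r,r')|\le C/\epsilon$.

\emph{(iii)} For $\xi,v,v'>0$, the quantity $\epsilon\,G_{R_*-\epsilon\xi}(R_*-\epsilon v,R_*-\epsilon v')$ has a limit $\mathcal G_\xi(v,v')>0$ as $\epsilon\downarrow0$. Moreover $\int_0^1\mathcal G_1(1,v)v^{-1/2}\dd v\le n/2$.
\end{lemma}
\begin{proof}
By \eqref{eq:w} and \eqref{eq:abel}, the image of $(a^2-2r)^{-1/2}$ is
\[
\int_0^\infty f(\ell)\sinh(a\ell)e_\ell(r)\dd\ell\le\frac\nu2\int_0^\infty e^{-a\ell}e_\ell(r)\dd\ell=\frac\nu2(a^2-2r)^{-1/2}.
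\]
This is (i). From $I_0(z)\sim e^z/\sqrt{2\pi z}$ we obtain
\[
K(R_*-t,R_*-t')\le\frac C{t+t'},\qquad\epsilon K(R_*-\epsilon v,R_*-\epsilon v')\to\frac n{2\pi(v+v')}.
\]
For (ii) it suffices to take real arguments and $R=R_*-\epsilon$. In the term $k\ge1$, bound the last factor by $C\epsilon^{-1/2}(R_*-r_k)^{-1/2}$, apply (i) $k-1$ times, and bound the first factor by $C/(R_*-r_1)$. The result is at most $C(\nu/2)^k/\epsilon$, which is summable.

Each term converges after rescaling, by dominated convergence, so the limit in (iii) exists. The kernel $\frac n{2\pi(v+v')}\sqrt{v/v'}\dd v'$ on $(0,\infty)$ has total mass $n/2$, so it defines a killed Markov chain. The integral in (iii) is the probability that this chain, started at $1$, ever enters $(0,1)$. For that it must survive its first step.
\end{proof}

By a \emph{source} we mean an entire function $S$ that is real on $\mathbb R$. The Neumann series define
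\[
u=(1-K)^{-1}S,\qquad u_R=(1-K_R)^{-1}S=S+\int_0^RG_R(\cdot,r')S(r')\dd r'.
\]
For $S=1$ we call these functions $\phi$ and $\phi_R$. The function $u_R(r)$ is holomorphic for $|R|,|r|<R_*$. For real arguments both functions are bounded by $C(R_*-r)^{-1/2}$, and $u_R\to u$ pointwise as $R\uparrow R_*$. Subtracting and differentiating the defining equations gives
\begin{equation}\label{eq:section}
u_R(r)=u(r)-\int_R^{R_*}G_R(r,r')u(r')\dd r',\qquad\partial_Ru_R(r)=G_R(r,R)u_R(R).
\end{equation}

\subsection{Behaviour at the edge}

\begin{lemma}\label{lem:edge}
Let $u=(1-K)^{-1}S$ and $W_u(\ell)=\int_0^{R_*}ue_\ell\dd r$. There are real numbers $c_0,c_1,c_2$, linear in $S$, such that
\begin{equation}\label{eq:edge}
\ell e^{-a\ell}W_u(\ell)=c_0\ell^{-b}+c_1\ell^{b-2}+c_2\ell^{-b-2}+O(\ell^{b-4})\qquad(\ell\to\infty).
\end{equation}
Suppose that this equals $(c_u+o(1))\ell^{-\beta}$ with $\beta\in\{b,2-b,2+b\}$ and $c_u\in\mathbb R$, and let $\alpha=\beta-\frac12$. Then $u(R_*-t)=O(|t|^\alpha)$ as $t\to0$ in every sector $|\arg t|\le\theta<\pi/2$, and for real $t\downarrow0$,
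\begin{equation}\label{eq:uedge}
u(R_*-t)=\frac{n\,\Gamma(-\alpha)}{\sqrt{2\pi a}}\,(c_u+o(1))\,(t/a)^\alpha.
\end{equation}
\end{lemma}
\begin{proof}
We have $|W_u(\ell)|\le C\sinh(a\ell)/\ell$ and
\begin{equation}\label{eq:uW}
u=S+\int_0^\infty\ell f(\ell)W_u(\ell)e_\ell\dd\ell.
\end{equation}
The Laplace transform of $W_u$ is $\omega(z)=\int_0^{R_*}u(r)(z^2-2r)^{-1/2}\dd r$. It is holomorphic off $[-a,a]$, extends continuously to both sides of $(0,a)$, and is $O(\log\frac1{|z-a|})$ near $a$. For $0<z<a$, equations \eqref{eq:abel} and \eqref{eq:uW} give
\begin{equation}\label{eq:RH}
\tfrac12\big(\omega(z+i0)+\omega(z-i0)\big)=\mathcal Au(z)=\mathcal AS(z)+\int_0^\infty f(\ell)W_u(\ell)\sinh(\ell z)\dd\ell.
\end{equation}
By \eqref{eq:w}, the right-hand side differs from $\frac n2\omega(2a-z)$ by a function holomorphic at $a$. Since $n\ne\pm2$, every germ holomorphic at $0$ is of the form $2Q(-\zeta)-nQ(\zeta)$. After subtracting a suitable germ $Q$ from $\omega(a+\zeta)$, we obtain a function $v$, defined for small $\zeta$ with $|\arg\zeta|\le\pi$, such that
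\[
v(e^{i\pi}\zeta)+v(e^{-i\pi}\zeta)=n\,v(\zeta)\qquad(\zeta>0).
\]
On the upper half-disc put $v_\pm(\zeta)=\zeta^{\mp b}\big(v(\zeta)-e^{\mp i\pi b}v(e^{-i\pi}\zeta)\big)$. The last relation says that $v_\pm$ takes the same value at $\zeta$ and $e^{i\pi}\zeta$ for $\zeta>0$. By Morera's theorem $v_\pm$ is a holomorphic function of $\zeta^2$ on a punctured disc. The logarithmic bound makes the singularity removable and forces $v_-(0)=0$. Solving for $v$ gives
\[
v(\zeta)=\zeta^bE_1(\zeta^2)+\zeta^{2-b}E_2(\zeta^2)
\]
with $E_1,E_2$ holomorphic at $0$. Now $W_u(\ell)=\int_{-a}^a\rho(z)e^{\ell z}\dd z$, where
\begin{equation}\label{eq:rho}
\rho(z)=\frac1\pi\int_{z^2/2}^{R_*}\frac{u(r)\dd r}{\sqrt{2r-z^2}}
\end{equation}
is bounded and equals $-\frac1\pi\operatorname{Im}\omega(z+i0)$. Near $a$ it is the jump of $v$, up to a constant factor. Watson's lemma gives \eqref{eq:edge}.

For the second claim, differentiate \eqref{eq:uW} $k$ times, with $k=0$ if $\beta=b$ and $k=2$ otherwise. We have $e_\ell^{(k)}(r)=(\ell/\sqrt{2r})^kI_k(\ell\sqrt{2r})$ and $|e^{(k)}_\ell(r)|\le e^{(k)}_\ell(|r|)$. At $r=R_*-t$ the integral is governed by $\frac{nc_u}{a^k\sqrt{2\pi a}}\int\ell^{k-1-\alpha}e^{-\ell t/a}\dd\ell$. This proves the $k$ times differentiated form of both statements. If $\beta=2\pm b$, then $\beta>\frac32$, so $u$ and $u'$ are continuous on $|r|\le R_*$. Both vanish at $R_*$, since otherwise the left-hand side of \eqref{eq:edge} would have exact order $\ell^{-1/2}$ or $\ell^{-3/2}$. We conclude by integrating twice from $R_*$.
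\end{proof}

We say that a function $h(R)$ has \emph{order} $\lambda$ and \emph{amplitude} $A$ if $\epsilon^{-\lambda}h(R_*-\epsilon\xi)\to A\xi^\lambda$ as $\epsilon\downarrow0$, locally uniformly in $\operatorname{Re}\xi>0$. The amplitude may vanish. Such asymptotics can be multiplied and differentiated.

\begin{lemma}\label{lem:order}
The function $G_{ij}=\partial_r^i\partial_{r'}^jG_R(r,r')|_{r=r'=R}$ has order $-1-i-j$. Its amplitude is nonnegative, and positive for $i=j=0$. In the setting of Lemma~\ref{lem:edge}, $u_R^{(k)}(R)$ has order $\alpha-k$. For $k=0$ its amplitude is $c_u$ times a positive constant.
\end{lemma}
\begin{proof}
Consider $\epsilon\,G_{R_*-\epsilon\xi}(R_*-\epsilon v,R_*-\epsilon v')$ and $\epsilon^{-\alpha}u_{R_*-\epsilon\xi}(R_*-\epsilon v)$, with $\xi,v,v'$ in the right half-plane. Use the first identity of \eqref{eq:section} along the straight segment from $R$ to $R_*$. By Lemmas~\ref{lem:res} and~\ref{lem:edge}, both functions are locally bounded as $\epsilon\downarrow0$ and converge for real arguments. By Vitali's theorem they converge locally uniformly, with all derivatives. The limits are homogeneous, as one sees by rescaling $\epsilon$.

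The amplitude of $u_R(R)$ is the constant in \eqref{eq:uedge} times $1-\int_0^1\mathcal G_1(1,v)v^\alpha\dd v$. This factor is at least $1-n/2$, because $\alpha>-\frac12$. Finally $\Gamma(-\alpha)>0$ for all three values of $\alpha$.
\end{proof}

\section{The phase diagram}

In this section we solve \eqref{eq:lin} with $R$ as the independent variable, and decide which singularity occurs at which tension.

\subsection{Three types of critical point}

It is useful to allow any source $S$ in place of $\Phi$. For $0\le R<R_*$ define
\[
x(R)=\frac{u_R(R)}{\phi_R(R)},\qquad Y_R=x(R)\phi_R-u_R,\qquad M(R)=-Y_R'(R).
\]
All three are linear in $S$. We have $Y_R=x(R)-S+K_RY_R$ and $Y_R(R)=0$. Differentiating in $R$ yields
\begin{equation}\label{eq:flow}
\partial_RY_R=x'(R)\phi_R,\qquad M(R)=x'(R)\phi_R(R).
\end{equation}
For $S=\Phi$ we have $x(R)=R+O(R^2)$, and the series $R(x)$ of \eqref{eq:lin} is the inverse of $x(R)$.

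Since $\phi\ge1$, the left-hand side of \eqref{eq:edge} for $u=\phi$ is at least $c\ell^{-1/2}$. Hence $c_0(1)>0$, and $\phi_R(R)$ has order $b-\frac12$ with positive amplitude. Define
\[
x_*=\frac{c_0(S)}{c_0(1)},\qquad Y_*=(1-K)^{-1}(x_*-S),\qquad A=c_1(x_*-S),\qquad B=c_2(x_*-S).
\]
The source $x_*-S$ has $c_0=0$, and $(1-K_R)^{-1}(x_*-S)=Y_R+(x_*-x(R))\phi_R$. Lemma~\ref{lem:order} and \eqref{eq:flow} therefore give the following orders, in the notation \eqref{eq:par}:
\begin{equation}\label{eq:orders}
x_*-x(R):\ p,\qquad M(R):\ \alpha-1,\qquad Y_R^{(k)}(R):\ \alpha-k.
\end{equation}
This always holds with $\beta=2-b$, and the first two amplitudes are then positive multiples of $A$. If $A=0$, it holds with $\beta=2+b$ and $B$ in place of $A$. In particular $x(R)\to x_*$ and $Y_R\to Y_*$ as $R\uparrow R_*$.

\begin{lemma}\label{lem:three}
Let $S=\Phi$. Let $R_c$ be the first zero of $M$ in $[0,R_*)$, or $R_c=R_*$ if there is none. Then $R_c\le j_0^2/8\pi^2$, where $j_0$ is the first zero of $J_0$, and one of the following holds:
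\begin{itemize}
\item[] \emph{generic:} $R_c<R_*$, $M'(R_c)<0$ and $Y_{R_c}''(R_c)>0$;
\item[] \emph{dense:} $R_c=R_*$ and $A>0$;
\item[] \emph{dilute:} $R_c=R_*$, $A=0$ and $B>0$.
\end{itemize}
\end{lemma}
\begin{proof}
For $r\le R<R_c$, equation \eqref{eq:flow} gives $Y_R(r)=\int_r^Rx'(R')\phi_{R'}(r)\dd R'\ge0$. Hence $Y_R+\Phi=x(R)+K_RY_R$ has nonnegative Taylor coefficients. It follows that $0<M(R)\le\Phi'(R)=J_0(2\pi\sqrt{2R})$, which bounds $R_c$. On $[0,j_0^2/8\pi^2]$ we have $-\Phi''\ge c$. Thus $Y_R''\ge c$ on $[0,R_c)$, and
\[
M'(R)=-Y_R''(R)-x'(R)\phi_R'(R)\le-c.
\]
This settles the case $R_c<R_*$.

If $R_c=R_*$, then $Y_*''\ge c$ in the limit. As $Y_*$ and $Y_*'$ vanish at $R_*$, we get $Y_*(R_*-t)\ge ct^2/2$. The left-hand side of \eqref{eq:edge} for $u=Y_*$ is then at least $c\ell^{-5/2}$. Since $4-b>\frac52$, one of $A,B$ is nonzero, and the first nonzero one is positive.
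\end{proof}

We set $x_c=x(R_c)$ in the generic case and $x_c=x_*$ otherwise.

\subsection{A maximum principle}

The next lemma adapts the maximum principle for the half-Laplacian on odd functions.

\begin{lemma}\label{lem:max}
If a source satisfies $(\mathcal AS)''\ge0$ on $(0,a)$, then $M\ge0$ on $[0,R_*)$.
\end{lemma}
\begin{proof}
Fix $R>0$ and let $z_0=\sqrt{2R}$. Define $\rho$ by \eqref{eq:rho} with $Y_R\mathbf 1_{[0,R]}$ in place of $u$, and put $\sigma=-\rho'$. For $|z|<z_0$,
\[
\sigma(z)=-\frac z\pi\int_0^{\sqrt{z_0^2-z^2}}Y_R'\Big(\frac{z^2+v^2}2\Big)\dd v.
\]
So $\sigma$ is odd and continuous, is smooth on $(-z_0,z_0)$, and vanishes elsewhere. Also $\sigma(z)/\sqrt{z_0^2-z^2}\to z_0M(R)/\pi$ as $z\uparrow z_0$. It suffices to prove $\sigma\ge0$ on $(0,z_0)$.

Let $W(\ell)=\int\rho(z)e^{\ell z}\dd z$, so that $\ell W(\ell)=2\int_0^{z_0}\sigma(z)\sinh(\ell z)\dd z$. As in \eqref{eq:RH},
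\[
\mathrm{p.v.}\!\int\frac{\rho(z')\dd z'}{z-z'}=x(R)z-\mathcal AS(z)+\int_0^\infty f(\ell)W(\ell)\sinh(\ell z)\dd\ell\qquad(0<z<z_0).
\]
Differentiate twice and use that $\sigma$ is odd. This gives
\begin{equation}\label{eq:max}
(\mathcal AS)''(z)=\mathrm{p.v.}\!\int_0^\infty\big(\sigma(z)-\sigma(z')\big)\big(k_0-k\mathbf 1_{z'<z_0}\big)\dd z'+\sigma(z)\Big(\frac2z+\int_0^{z_0}k\dd z'\Big),
\end{equation}
where
\[
k_0=\frac1{(z-z')^2}-\frac1{(z+z')^2},\qquad k=2\int_0^\infty\ell f(\ell)\sinh(\ell z)\sinh(\ell z')\dd\ell\ge0.
\]
Insert the bound $f(\ell)\le2\sum_{j\ge1}e^{-js\ell}$. For $z,z'\in(0,s/2)$ we find
\[
k_0-k\ge\sum_{j\in\mathbb Z}\Big(\frac1{(z-z'+js)^2}-\frac1{(z+z'+js)^2}\Big)=\frac{\pi^2/s^2}{\sin^2\frac{\pi(z-z')}s}-\frac{\pi^2/s^2}{\sin^2\frac{\pi(z+z')}s}\ge0.
\]
At a negative minimum of $\sigma$ on $[0,\infty)$, the right-hand side of \eqref{eq:max} would thus be negative.
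\end{proof}

\subsection{Uniqueness of the transition}

\begin{proposition}\label{prop:phase}
There is $s_c\in[0.64,0.77]$ such that the model is dense for $s<s_c$, dilute for $s=s_c$ and generic for $s>s_c$. The function $x_*(s)$ is entire, and $x_c-x_*\sim C(s-s_c)^{1/b}$ as $s\downarrow s_c$.
\end{proposition}
\begin{proof}
Divide $r$, $R$, $x$ and $Y$ by $s^2$. This leaves $M$ unchanged and turns the kernel into that of $s=1$, so that $a=\frac12$. The tension now appears only in the source $\Phi_s(r)=s^{-2}\Phi(s^2r)$. Let $M_s$ and $x_s$ denote the corresponding functions. From $(\mathcal A\Phi)'=z\mathcal A(\Phi')$ and \eqref{eq:abel},
\[
U_s(z):=(\mathcal A\Phi_s)''(z)=z\,\Theta(2\pi sz),\qquad\Theta(y)=\frac{\sin y}y+\cos y.
\]
Here $\Theta'<0$ on $(0,\pi]$, and the first zero of $\Theta$ is $2.028\ldots$. By Lemma~\ref{lem:max}, every linear inequality between the functions $U_s$ on $(0,\frac12)$ passes to the functions $M_s$.

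By Lemma~\ref{lem:three}, the non-generic tensions are those with $M_s\ge0$. They form a closed subset of $(0,j_0/\pi]$, where $j_0/\pi<0.77$. This set contains $(0,0.64]$, where $U_s\ge0$. Since $U_s$ decreases in $s\in(0,1]$, the set is an interval $(0,s_c]$.

The function $U_{1/2}$ lies between two positive multiples of $z$. Hence $M_s\ge M_{s_c}-C|s-s_c|M_{1/2}$. The ratio $M_{s_c}/M_{1/2}$ therefore has infimum $0$, for otherwise some $s>s_c$ would be non-generic. Both functions are positive and continuous on $[0,R_*)$, and each is asymptotic to a positive multiple of $(R_*-R)^{1/2\pm b}$. So $s_c$ is dilute and $\frac12$ is dense. For $s<s_c$ and $\theta<1$ close to $1$, we have $U_s-\theta U_{s_c}\ge cz$. Then $M_s\ge cM_{1/2}$, and $s$ is dense.

The value $x_s(R)$ is the average of $\Phi_s$ for a probability measure on $[0,R]$ that does not depend on $s$. A weak limit point of these measures represents $x_*(s)$, which is therefore entire.

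Finally, let $\tilde U$ and $\tilde M$ correspond to the source $-\partial_s\Phi_s|_{s_c}$. We have $\tilde U>0$ on $(0,\frac12]$, so $\tilde U+\theta U_{s_c}\ge cz$ for small $\theta>0$. Hence $\tilde M\ge cM_{1/2}-\theta M_{s_c}$, and $\tilde M$ has order $\frac12-b$ with positive amplitude. Put $\delta=s-s_c$ and $\epsilon=R_*-R$. Taylor's formula for $U_s$ gives $M_s=M_{s_c}-\delta\tilde M+O(\delta^2M_{1/2})$. By \eqref{eq:flow}, there are $A',B'>0$ such that
\[
x_s'(R)=(B'+o(1))\,\epsilon-(A'+o(1))\,\delta\,\epsilon^{1-2b}\qquad(\epsilon,\delta\downarrow0).
\]
As $M_{s_c}>0$, the first zero of $M_s$ tends to $R_*$. It thus occurs at $\epsilon_c\sim(A'\delta/B')^{1/(2b)}$. Integrating over $0<\epsilon<\epsilon_c$ gives $x_c-x_*\sim B'\big(\frac1{2-2b}-\frac12\big)\epsilon_c^2$.
\end{proof}

\section{Asymptotics of the partition functions}

We return to the unscaled variables and to $S=\Phi$. Recall that a $\Delta$-domain at $x_c$ is a set $\{|x|<x_c+\delta,\ x\ne x_c,\ |\arg(x_c-x)|<\frac\pi2+\delta\}$. By the transfer theorem \cite[Chapter~VI]{FS}, a function holomorphic there and asymptotic to $(1-x/x_c)^{-\lambda}$, with $\lambda>0$, has coefficients asymptotic to $x_c^{-N}N^{\lambda-1}/\Gamma(\lambda)$.

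\subsection{Analytic continuation}

\begin{lemma}\label{lem:delta}
The series $R(x)$ extends to a $\Delta$-domain at $x_c$, on which $|R|<R_*$ and $M\ne0$. As $x\to x_c$ there, $R_c-R\sim c(x_c-x)^{1/p}$, where we set $p=2$ in the generic phase.
\end{lemma}
\begin{proof}
By \eqref{eq:dF}, $R$ is a generating function of volumes. Its coefficients in $x$ are nonnegative, and those of $x$ and $x^2$ are positive. The map $R\mapsto x(R)$ is an analytic diffeomorphism from $[0,R_c)$ to $[0,x_c)$. By Pringsheim's theorem $R(x)$ converges for $|x|\le x_c$, with $R(x_c)=R_c$. At all other points of this disc, $|R(x)|<R_c$.

Write $\Phi(r)=r\prod_k(1-r/r_k)$, where all $r_k>j_0^2/8\pi^2$. Then
\[
1-\frac{RM}{\Phi(R)}=\sum_k\frac R{r_k-R}+\prod_k\Big(1-\frac R{r_k}\Big)^{-1}\int e_\ell'(R)\dd\mu(\ell).
\]
This series in $x$ has nonnegative coefficients and a positive linear term, and it is less than $1$ on $[0,x_c)$. Its real part is therefore less than $1$ for $|x|\le x_c$, $x\ne x_c$, and so $M\ne0$ there. By \eqref{eq:section}, the $R$-derivative of $x\phi_R(R)-u_R(R)$ at a zero equals $-M$. The implicit function theorem continues $R$ across every point of the circle other than $x_c$.

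Near $x_c$ we use $x_c-x(R)\sim c(R_c-R)^p$. This holds in every sector $|\arg(R_c-R)|\le\theta<\frac\pi2$ and may be differentiated. The derivative of $(x_c-x(R))^{1/p}$ thus tends to a nonzero constant, so this function is univalent on a small truncated sector. Since $p>1$, we can choose $p\theta>\frac\pi2$. The inverse then provides the remaining continuation.
\end{proof}

\subsection{Summing over topologies}

\begin{lemma}\label{lem:poly}
For $g\ge2$, the series $\mathcal F_g$ is a polynomial with nonnegative coefficients in $1/M$, the $T_k$ with $k\ge2$, and the $G_{ij}$. For any real $\alpha$, give $M,T_k,G_{ij}$ the degrees $\alpha-1$, $\alpha-k$, $-1-i-j$. Then the polynomial is homogeneous of degree $(2-2g)(\alpha+\frac12)$. It contains the monomials $G_{00}^{3g-3}M^{2-2g}$ and $T_2^{3g-3}M^{5-5g}$.
\end{lemma}
\begin{proof}
In a stable graph, forget the legs, repeatedly delete the genus-$0$ vertices of valence $1$, and then suppress those of valence $2$. What remains is one of finitely many stable graphs of genus $g$ without legs. The legs and deleted trees sum to the weight $\mu$ of \eqref{eq:mu}. A remaining vertex of genus $h$ and valence $k$ therefore contributes $\partial^\mu_{\ell_1}\cdots\partial^\mu_{\ell_k}F_h[\mu]$.

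The derivation $\partial_\ell^\mu$ acts by
\[
R\mapsto\frac{e_\ell(R)}M,\qquad T_k\mapsto e_\ell^{(k)}(R)+\frac{T_{k+1}e_\ell(R)}M,\qquad\frac1M\mapsto\frac{e_\ell'(R)}{M^2}+\frac{T_2e_\ell(R)}{M^3}.
\]
It preserves nonnegativity of coefficients. If $e_\ell^{(i)}(R)$ has degree $-\frac12-i$, it lowers degrees by $\alpha+\frac12$. By \eqref{eq:IZ} and \eqref{eq:dF}, the vertex contribution is thus a polynomial with nonnegative coefficients and of degree $(2-2h-k)(\alpha+\frac12)$. Each monomial has one factor $e_\ell^{(i)}(R)$ per half-edge.

A remaining edge stands for a chain of loops separated by annuli. By the second formula of \eqref{eq:dF}, summing over such chains replaces $e^{(i)}_\ell(R)e^{(j)}_{\ell'}(R)$ by $G_{ij}$. The first of the two monomials comes from the trivalent graphs with genus-$0$ vertices, and the second from the graph without edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}]
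The statements about $s_c$ and $x_*$ are in Proposition~\ref{prop:phase}. By Lemma~\ref{lem:delta}, all functions below are holomorphic on a $\Delta$-domain. In the generic phase $M\sim c(x_c-x)^{1/2}$, while $T_k$, $G_{ij}$ and $\phi_R(R)$ have finite limits. In the other two phases we use \eqref{eq:orders} and the identity $2\beta/p=2-\gs$.

\emph{Genus $g\ge2$.} Let $s\le s_c$. The amplitude of $T_k$ is nonnegative, since $T_k+\Phi^{(k)}(R)\ge0$ and $\alpha-k<0$. All monomials in Lemma~\ref{lem:poly} then have order $(2-2g)\beta$ and nonnegative amplitude, and $G_{00}^{3g-3}M^{2-2g}$ has positive amplitude. If $s>s_c$, apply the homogeneity with $\alpha=2$. It shows that $T_2^{3g-3}M^{5-5g}$ is the only monomial with the top power of $1/M$. In all phases
\[
\mathcal F_g\sim c\,(x_c-x)^{(2-\gs)(1-g)}.
\]

\emph{Genus $1$.} Deleting trees leaves a single vertex of genus $1$ or a cycle of annuli. Hence
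\[
\mathcal F_1=-\frac{\log M}{24}+\sum_{k\ge1}\frac{\operatorname{Tr}K_R^k}{2k},\qquad\mathcal F_1'=R'(x)\Big(-\frac{M'(R)}{24M}+\frac{G_{00}}2\Big)\sim\frac c{x_c-x}.
\]

\emph{Genus $0$.} We have $\mathcal F_0'=W(0)=\int_0^RY\dd r$, so $\mathcal F_0''=\int_0^R\phi_R\dd r$. By \eqref{eq:section} the $R$-derivative of this integral is $\phi_R(R)^2$. Then \eqref{eq:flow} gives $\mathcal F_0'''=\phi_R(R)^3/M$, which for $s\le s_c$ has order $2\beta-3p$. In all phases $\mathcal F_0'''\sim c(x_c-x)^{-1-\gs}$, with $\gs>-1$.

The transfer theorem finishes the proof in each case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
The other ends of the component containing the three cusps carry the weight $\mu$. Expanding \cite[Theorem~5]{BMZ} to second order, as in \cite[Corollary~6]{BMZ}, gives
\[
\operatorname{Var}D=\frac{[x^N]\,T_2M^{-2}}{6\,[x^N]\,M^{-1}}-\frac{\pi^2}3.
\]
The generic case follows by transfer. For $s\le s_c$, convexity gives $Y_R(r')\ge M\cdot(R-r')$. With $\epsilon=R_*-R$, we also have $\partial_r^2K(R,r')\ge c\epsilon^{-3}$ for $r'\in[R-\epsilon,R]$. So \eqref{eq:lin} yields $T_2\ge cM/\epsilon$, and $T_2$ has positive amplitude. By \eqref{eq:orders} and transfer, the ratio is asymptotic to $cN^{1/p}$.
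\end{proof}

\section{Loops and conformal structure of the critical disk}

From now on $s\le s_c$ and $x=x_c$, so that $R=R_*$ and $a<\frac12$. Letting $x\uparrow x_c$, the partition functions of the disk and the pointed disk become $W(L)=\int_0^{R_*}Y_*e_L\dd r$ and $P(L)=\partial_xW(L)=\int_0^{R_*}\phi e_L\dd r$. Lemmas~\ref{lem:edge} and~\ref{lem:three} give constants $c_W,c_P>0$ with
\begin{equation}\label{eq:WP}
LW(L)\sim c_We^{aL}L^{-\beta},\qquad LP(L)\sim c_Pe^{aL}L^{-b}.
\end{equation}

\subsection{Lengths and nesting}

\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
Let $h\ge0$ be bounded and continuous, and vanish near $0$. Let $Y_h=\int e_\ell\dd\mu_h-\Phi$ for the weight $\mu_h=e^{-h(\ell/L)}\mu$. If $\ell_i$ are the outermost loop lengths, we claim that
\begin{equation}\label{eq:lap}
\E\,e^{-\sum_ih(\ell_i/L)}=\frac{\partial_L^\mu F_0[\mu_h]}{W(L)}=\frac{\int_0^{R_*}\max(Y_h,0)\,e_L\dd r}{\int_0^{R_*}Y_*e_L\dd r}.
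\end{equation}
The first equality is the gasket decomposition. For the second, replace $\mu_h$ by $\theta\mu_h$ with $0\le\theta<1$. The corresponding function $Y$ is convex on $[0,R_*]$, nonnegative at $0$ and negative at $R_*$. It has a single root, which is simple and hence analytic in $\theta$. By Pringsheim's theorem, \eqref{eq:dF} holds as a convergent series in $\theta$. Now let $\theta\uparrow1$.

Substitute $r=R_*-a\lambda/L$. By \eqref{eq:uedge} and \eqref{eq:WP},
\[
\frac{\sqrt{2\pi a}}{nc_W}L^\alpha Y_h(r)\to\Psi_h(\lambda):=\Gamma(-\alpha)\lambda^\alpha-\int_0^\infty(1-e^{-h(y)})e^{-\lambda y}\frac{\dd y}{y^{1+\alpha}}.
\]
Moreover $Y_h\le Y_*\le C(\lambda/L)^\alpha$, and $e_L(r)/e_L(R_*)$ tends to $e^{-\lambda}$ and is at most $Ce^{-\lambda/2}$. So \eqref{eq:lap} converges to $\int_0^\infty\max(\Psi_h,0)e^{-\lambda}\dd\lambda$, divided by the same integral for $h=0$.

For the stable process $\xi$, the process $\exp\big(-\lambda\xi_t-\sum_{t'\le t}h(\Delta\xi_{t'})-t\Psi_h(\lambda)\big)$ is a martingale. If $q=\Psi_h(\lambda)\ge0$, it is bounded up to time $\tau$, which gives $\E\,e^{-q\tau-\sum h}=e^{-\lambda}$. As $\Psi_h$ is increasing, integration over $q>0$ yields $\E[\tau^{-1}e^{-\sum h}]=\int_0^\infty\max(\Psi_h,0)e^{-\lambda}\dd\lambda$. The Laplace functionals therefore converge to the required limit.
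\end{proof}

By \eqref{eq:dF}, the pointed disks with $\nest(\X)=k$ have total weight $\int_0^{R_*}(K^k1)e_L\dd r$. For small $|\lambda|$ the function $e^\lambda w$ satisfies \eqref{eq:w}, with $b$ replaced by $b_\lambda=\frac1\pi\arccos(ne^\lambda/2)$. Applying Lemma~\ref{lem:edge} to it gives
\[
\frac{\log\E\,e^{\lambda\nest(\X)}}{\log L}\to b-b_\lambda.
\]
The left-hand side is convex in $\lambda$, so the derivatives at $0$ converge:
\begin{equation}\label{eq:nest}
\E[\nest(\X)]\sim\frac{\cot\pi b}\pi\log L.
\end{equation}

\subsection{The modulus of a pair of pants}

Take a pair of pants with cuff lengths $L>0$ and $y,z\ge0$, where length zero means a cusp. Attach flat cylinders to the geodesic cuffs and fill in the punctures. Each end has a coordinate $\xi$, unique up to rotation, that maps the cylinder or the inside of the unit horocycle to the punctured unit disc. Place the three ends at $0,1,\infty$, and let $\rho_1,\rho_2$ be the conformal radii of the first two discs. We set
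\[
m(L,y,z)=-\log(\rho_1\rho_2).
\]
This is the same M\"obius invariant of two pointed discs as $\md(\X)$. Both are nonnegative by Lavrentiev's inequality, because the discs are disjoint. Write $H(v)=-v\log v-(1-v)\log(1-v)$.

\begin{lemma}\label{lem:pants}
\emph{(i)} $m\le C\Big(1+\frac1L+\frac{\mathbf 1_{y>0}}y+\log\frac{2+L+y+z}{1+\min(L,y)}\Big)$.

\emph{(ii)} If $d=(1+|L-y|+z)/L\le\frac12$, then $m\le Cd^2\log(1/d)$.

\emph{(iii)} Let $L\to\infty$ and $y/L\to v>0$. If $z/L$ tends to $1-v$, to $v-1$ or to $1+v$, then $m$ tends respectively to
\[
\frac{1-v}vH(v),\qquad(v-1)H\Big(\frac1v\Big),\qquad\frac{(1+v)^2}vH\Big(\frac v{1+v}\Big).
\]
\end{lemma}
\begin{proof}
Let $(\lambda_1,\lambda_2,\lambda_3)=(L,y,z)/2\pi$ and $\vartheta_c(t)=\operatorname{Im}\log\Gamma(c+it)$. We start from the formula (see \cite{Firat})
\begin{equation}\label{eq:radius}
\lambda_1\log\rho_1=2\vartheta_1(\lambda_1)-\frac\pi2-\sum_{\pm,\pm}\vartheta_{1/2}\Big(\frac{\lambda_1\pm\lambda_2\pm\lambda_3}2\Big).
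\end{equation}
Since the branch matters, we recall the derivation. The developing map extends over the $j$th cylinder as a M\"obius image of $\xi^{i\lambda_j}$. It is therefore a ratio of solutions of the hypergeometric equation with exponent differences $i\lambda_j$. Normalize it to behave as $\zeta^{i\lambda_1}$ at $\zeta=0$. The first cuff then develops onto the ray of argument $\lambda_1\log\rho_1$. This ray is orthogonal to the line preserved by the holonomy. That line contains the fixed points of the holonomy around $\zeta=1$, which by Gauss's connection formula are
\[
\frac{\Gamma(1+i\lambda_1)}{\Gamma(1-i\lambda_1)}\prod_{\pm}\frac{\Gamma\big(\frac12(1-i\lambda_1+i\varepsilon\lambda_2\pm i\lambda_3)\big)}{\Gamma\big(\frac12(1+i\lambda_1+i\varepsilon\lambda_2\pm i\lambda_3)\big)},\qquad\varepsilon=\pm1.
\]
This proves \eqref{eq:radius} up to a multiple of $\pi$, which is constant by continuity. When a cuff shrinks, its collar converges to a cusp neighbourhood and $e^{2\pi-\pi/(2\lambda_j)}\xi$ converges to the cusp coordinate. Hence $\rho_je^{\pi/(2\lambda_j)-2\pi}$ converges to the radius at the cusp. This forces the multiple to be zero. It also shows that $\log\rho_2=O(\log(2+L+z))$ when $y=0$, since $\vartheta_{1/2}'(t)=O(\log(2+|t|))$.

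Let $\mathsf h(t)=t\log|t|$. By Stirling's formula, both $\vartheta_{1/2}(t)$ and, for $t>0$, $\vartheta_1(t)-\frac\pi4$ equal $\mathsf h(t)-t+O(\frac1{1+|t|})$. The linear terms cancel in \eqref{eq:radius}, so
\begin{equation}\label{eq:stir}
\log\rho_1=2\log L-\frac1L\sum_{\pm,\pm}\mathsf h\Big(\frac{L\pm y\pm z}2\Big)+O\Big(\frac1L\Big).
\end{equation}
The main term is scale invariant, and the formula for $\rho_2$ has $L$ and $y$ exchanged. Evaluating the main terms when one length is the sum of the other two gives (iii). The normalized sum in \eqref{eq:stir} consists of two averages of $1+\log|t|$ over intervals of length $L$. Each lies between $\log L-C$ and $\log(L+y+z)+C$, which gives (i).

For (ii), put $U_\pm=\frac12(\lambda_1+\lambda_2\pm\lambda_3)$ and $V_\pm=\frac12(\lambda_1-\lambda_2\pm\lambda_3)$. As $\vartheta_{1/2}$ is odd,
\[
m=\Big(\frac1{\lambda_1}+\frac1{\lambda_2}\Big)\sum_\pm\vartheta_{1/2}(U_\pm)+\Big(\frac1{\lambda_1}-\frac1{\lambda_2}\Big)\sum_\pm\vartheta_{1/2}(V_\pm)-\sum_{j=1,2}\frac{2\vartheta_1(\lambda_j)-\pi/2}{\lambda_j}.
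\]
The Stirling remainders contribute $O((1+|L-y|)/L^2)=O(d^2)$. In the main term we may rescale so that $\lambda_1+\lambda_2=2$. Then $\mathsf h(U_+)+\mathsf h(U_-)$ and $\log(\lambda_1\lambda_2)$ are $O(d^2)$, and the middle term is $O(d^2\log(1/d))$.
\end{proof}

\subsection{Peeling and averaging over twists}\label{sec:peel}

Let $\mathsf g(t)=2\log(1+e^{-t/2})$ and
\[
\mathcal D_L(t)=\int_{-L}^L\frac{\dd t'}{1+e^{(t+t')/2}}=\mathsf g(t-L)-\mathsf g(t+L).
\]
The Mirzakhani--McShane identity \cite{Mirz} assigns weights of total sum $L$ to the embedded pairs of pants adjacent to a boundary of length $L$. We apply it to the gasket of the pointed critical disk, and select one pair of pants with these weights. Let $y$ be the length of the cuff on the side of the marked cusp, and $z$ the length of the other cuff.

Each of the two cuffs is either interior to the gasket or one of its ends. Put $\mu^\bullet=\delta_0+yf(y)P(y)\dd y$. By the integration formula, $LP(L)$ times the law of $(y,z)$ is the sum of the following four measures, in which the first factor is the Mirzakhani--McShane weight:
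\begin{equation}\label{eq:cases}
\begin{array}{lll}
(1)&\mathcal D_L(y+z)\ \,yP(y)\dd y\ \,zW(z)\dd z,&t=y+z-L,\\[3pt]
(2)&\frac12\big(\mathcal D_L(y+z)+\mathcal D_L(y-z)\big)\ yP(y)\dd y\ \mu(\mathrm dz),&t=y-z-L,\\[3pt]
(3)&\frac12\big(\mathcal D_L(y+z)+\mathcal D_L(z-y)\big)\ \mu^\bullet(\mathrm dy)\ zW(z)\dd z,\quad&t=z-y-L,\\[3pt]
(4)&L\ \mu^\bullet(\mathrm dy)\ \mu(\mathrm dz),&t=-y-z-L.
\end{array}
\end{equation}
In case (4) the gasket is itself a pair of pants. The variable $t$ is recorded for later use.

Given the case and the lengths, the surfaces $\X'$ and $\X''$ behind the two cuffs are an independent pointed and unpointed critical disk. They are glued on with independent uniform twists, because no weight depends on the twists. Behind a cusp there is nothing, and we put $\md(\X')=0$ if $y=0$. Repeating the step in $\X'$ gives a Markov chain of perimeters $L=L_0,L_1,\ldots$, which stops on reaching the marked cusp. Let $\mathfrak m(L)$ be the mean of $m(L,y,z)$ in one step, and let $\mathfrak q(L)$ be the probability that the cuff of length $y$ is a loop.

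\begin{lemma}\label{lem:twist}
We have $\E[\md(\X)]=\E\sum_k\mathfrak m(L_k)$ and $\E[\nest(\X)]=\E\sum_k\mathfrak q(L_k)$.
\end{lemma}
\begin{proof}
Each separating loop occurs exactly once as a cuff, which proves the second identity. For the first, it is enough to show that the average of $\md(\X)$ over the two twists is $m(L,y,z)+\md(\X')$. Indeed, all terms are nonnegative and $\X'$ has fewer cusps than $\X$, so we can then induct on the number of cusps.

Complete the pair of pants, $\X'$ and $\X''$ to spheres. Let $\xi_y,\xi'$ and $\xi_z,\xi''$ be the coordinates at the matching ends. They extend univalently slightly beyond the closed unit disc. Sew the spheres by $\xi_y\xi'=q'$ and $\xi_z\xi''=q''$, omitting a parameter if its cuff is a cusp. This defines a holomorphic family of possibly nodal spheres over a neighbourhood of the closed bidisc. For $|q'|=|q''|=1$ we recover the completion of $\X$, with twist angles $\arg q'$ and $\arg q''$.

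Let $\zeta$ be a global coordinate with a zero at the marked cusp and a pole at the outer end. Let $\Lambda$ be the product of the derivatives of $\zeta$ and $1/\zeta$ with respect to the canonical coordinates at these two points. It does not depend on the choice of $\zeta$, and $|\Lambda|=e^{-\md(\X)}$ on the torus. Only the node $q'=0$ separates the two points. Hence $\Lambda/q'$, or $\Lambda$ itself if $y=0$, is holomorphic and nonzero on the closed bidisc. At the origin its absolute value is $e^{-m(L,y,z)-\md(\X')}$. The mean value property of the logarithm of this absolute value proves the claim.
\end{proof}

\begin{lemma}\label{lem:rates}
As $L\to\infty$, we have $\mathfrak m(L)/\mathfrak q(L)\to\frac{(\beta-1)\pi\tan\pi b}b$.
\end{lemma}
\begin{proof}
In each line of \eqref{eq:cases} the first factor is at most $C\min(1,L)\,\mathsf g(t)$. The exponentials from \eqref{eq:WP} and from $f$ combine to $e^{at}$. Since $0<a<\frac12$, we have $\mathsf g(t)e^{at}\le Ce^{-c|t|}$. As $w$ is bounded, the law of $(y,z)$ in each case is at most
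\begin{equation}\label{eq:dom}
C(1+L)^be^{-c|t|}\,\big[\delta_0(\mathrm dy)+\min(y,y^{-b})\dd y\big]\,\big[\delta_0(\mathrm dz)+(1+z)^{-\beta}\dd z\big]
\end{equation}
for all $L>0$.

Fix a small $\delta>0$. By \eqref{eq:dom} and Lemma~\ref{lem:pants}(i), the region $|t|>\delta L$, which contains case (4), contributes an exponentially small amount to $\mathfrak m$ and $\mathfrak q$. Within $|t|\le\delta L$, the following regions contribute to $L^{\beta-1}\mathfrak m(L)$ at most $o(1)$ plus
\[
\begin{array}{lll}
C\delta^{3-\beta}\log(1/\delta)&\text{for }z\le\delta L,&\text{by Lemma~\ref{lem:pants}(ii), as }|L-y|\le z+|t|;\\
C\delta^{1-b}\log(1/\delta)&\text{for }y\le\delta L,&\text{by Lemma~\ref{lem:pants}(i), as $z$ is comparable to $L$};\\
C\delta^{\beta+b-1}\log(1/\delta)&\text{for }y\ge L/\delta,&\text{by Lemma~\ref{lem:pants}(i), as $z$ is comparable to $y$}.
\end{array}
\]
The last two bounds also hold for $\mathfrak q$, which receives nothing from the first region. All three exponents of $\delta$ are positive.

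On the remaining region we use the variables $v=y/L$ and $t$, and apply dominated convergence. The first factor in \eqref{eq:cases} tends to $\mathsf g(t)$ in case (1) and to $\frac12\mathsf g(t)$ in cases (2) and (3). Up to the common factor $c_WL^{1-\beta}\int\mathsf g(t)e^{at}\dd t$, the limiting densities of $v$ in the three cases are
\[
v^{-b}(1-v)^{-\beta}\mathbf 1_{v<1},\qquad\tfrac n2\,v^{-b}(v-1)^{-\beta}\mathbf 1_{v>1},\qquad\tfrac n2\,v^{-b}(1+v)^{-\beta}.
\]
Letting $\delta\downarrow0$ gives $\mathfrak m/\mathfrak q\to I/J$. Here $J$ is the integral of the third density,
\[
J=\cos(\pi b)\,\frac{\Gamma(1-b)\Gamma(\beta+b-1)}{\Gamma(\beta)},
\]
and $I$ is the sum of the integrals of the three densities against the limits in Lemma~\ref{lem:pants}(iii).

Put $(p_1,p_2,p_3)=(-b,\,2-\beta,\,\beta+b-2)$. These numbers sum to zero, and $\cos\pi p_1=\cos\pi p_2=\frac n2$. Let $E_{ij}=\int_0^1u^{p_i-1}(1-u)^{p_j-1}H(u)\dd u$. The substitutions $u=v$, $u=1/v$ and $u=v/(1+v)$ give
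\[
I=E_{12}+\cos(\pi p_2)E_{23}+\cos(\pi p_1)E_{13}.
\]
We evaluate this for generic $p_i>-1$ with sum zero, and conclude by continuity. Let $\psi=\Gamma'/\Gamma$ and $\Sigma=\sum_ip_i\psi(1+p_i)$. For $\{i,j,k\}=\{1,2,3\}$, differentiating the Beta integral and applying the reflection formulas gives
\begin{align*}
E_{ij}&=\frac{\Gamma(p_i)\Gamma(p_j)}{\Gamma(1-p_k)}\big(-p_k\psi(1-p_k)-p_i\psi(1+p_i)-p_j\psi(1+p_j)\big)\\
&=\frac{\Gamma(p_1)\Gamma(p_2)\Gamma(p_3)}\pi\big((1-\Sigma)\sin\pi p_k-\pi p_k\cos\pi p_k\big).
\end{align*}
In $I$ the terms with $1-\Sigma$ cancel, by the addition formula for the sine. What remains is
\[
I=\Gamma(p_1)\Gamma(p_2)\Gamma(1+p_3)\sin\pi p_1\sin\pi p_2=\frac{\pi^2\,\Gamma(\beta+b-1)}{\Gamma(1+b)\Gamma(\beta-1)}.
\]
Dividing by $J$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
We show that the steps taken from perimeters at most $L_*$ make a bounded contribution to Lemma~\ref{lem:twist}, for any large fixed $L_*$. From such a perimeter the chain stops with probability at least $x_c/P(L_*)$, by case (4) with $y=z=0$. The expected number of these steps is therefore bounded independently of $L$.

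By \eqref{eq:dom} and Lemma~\ref{lem:pants}(i), we have $\mathfrak m(L')\le C(1+1/L')$ for $L'\le L_*$. It remains to bound $\E\sum_{k\ge1}\mathbf 1_{L_k<1}/L_k$. The first factors in \eqref{eq:cases} have logarithmic derivative in $y$ between $-\frac12$ and $\frac12$. On $(0,1)$ the functions $yP(y)$ and $yf(y)P(y)$ are at most $Cy$. On $[L_*-1,L_*]$ they are bounded below by a positive constant. So in one step, from any perimeter,
\[
\E[\mathbf 1_{0<y<1}/y]\le C\,\mathbb P(L_*-1\le y\le L_*).
\]
Summing over the steps gives the required bound.

Lemmas~\ref{lem:twist} and~\ref{lem:rates} now show that for every $\delta>0$ and all $L\ge1$,
\[
\Big|\E[\md(\X)]-\frac{(\beta-1)\pi\tan\pi b}b\,\E[\nest(\X)]\Big|\le\delta\,\E[\nest(\X)]+C_\delta.
\]
Together with \eqref{eq:nest} and $\beta-1=1\pm b=4/\kappa$, this proves the theorem.
\end{proof}

\end{document}
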